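# Vanishing of the structure constants in the equivariant K-theory of Kac–Moody flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which monomials occur in the structure constants of the equivariant $K$-theory of a Kac–Moody flag variety, in the basis of Kostant and Kumar. Apart from a degree bound, the condition is the algebraic independence of explicit subtraction-free functions built from the Cartan matrix. It can be tested in randomized polynomial time, uniformly over all generalized Cartan matrices.

## 1. Introduction

Let $G$ be the complex Kac–Moody group of a generalized Cartan matrix $A$ of size $r$, not assumed symmetrizable. Let $W$ be its Weyl group and $X=G/B$ its flag variety. Kostant and Kumar [KK] constructed a basis $\{\hat\psi^w\}_{w\in W}$ of $K_T(X)$. Its structure constants are polynomials in the variables $\theta_i=e^{\alpha_i}-1$, and we write
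$$\hat\psi^u\hat\psi^v=\sum_{w}q_{u,v}^w\,\hat\psi^w,\qquad q_{u,v}^w=\sum_{\mathbf m\in\mathbb N^r}q_{u,v}^w(\mathbf m)\,\theta^{\mathbf m}.$$
The integers $q_{u,v}^w(0)$ are the structure constants of ordinary $K$-theory. Those with $|\mathbf m|=l(u)+l(v)-l(w)$ give, up to sign, the structure constants of equivariant cohomology.

Willems [W] computes $q_{u,v}^w$ by a recursion on Bott–Samelson varieties which involves cancellations. Brion [Br] determined the signs in ordinary $K$-theory. The equivariant sign theorem is due to Anderson, Griffeth and Miller [AGM] in finite type and to Kumar [Ku2] in the symmetrizable case. For the ordinary cohomology of $SL(n)/B$, counting rules were found recently by Lam [L] and by Hodges and Yin [HY]. Computing the constants is #P-hard already in that case (see [HY]).

We ask which of the integers $q_{u,v}^w(\mathbf m)$ vanish. In ordinary cohomology and finite type, Belkale and Kumar [BK] and Purbhoo [P] reduced this question to linear algebra on tangent spaces. Pak and Robichaux [PR] deduced a randomized polynomial time algorithm for the classical groups. See [CFXY] for equivariant cohomology in type $A$.

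There are two obstacles to going further. A coefficient in $K$-theory is an Euler characteristic, which can vanish on a nonempty intersection. Moreover, in indefinite type the roots involved can have height exponential in $l(w)$, so one cannot compute with matrices of the Lie algebra.

Our main result combines Theorems 5.4 and 6.1. Define $\mathbf M(w)\in\mathbb N^r$ by $\rho-w\rho=\sum_i M_i(w)\alpha_i$.

**Theorem.** *The coefficient $q_{u,v}^w(\mathbf m)$ is nonzero if and only if $u,v\le w$, $\mathbf m\le \mathbf M(w)$, and the Jacobian matrix $J$ of Section 5.1 has rank $l(u)+l(v)$. Deciding whether it is nonzero is in the class $\mathrm{RP}$. The input consists of $A$ and $\mathbf m$, written in binary, and reduced words for $u,v,w$.*

In particular, nonvanishing is in NP for all Kac–Moody groups at once. This is necessary for the existence of an efficiently verifiable counting rule. We do not obtain such a rule, nor a deterministic algorithm.

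Section 2 fixes the notation and extracts the highest monomial of $q_{u,v}^w$ from the formulas of [W]. Section 3 represents the basis by resolutions of opposite cells.

In Section 4 we follow the method of [Br] and [AGM] to identify each $|q_{u,v}^w(\mathbf m)|$ with the dimension of a space of logarithmic forms. The highest monomial provides one such form, and its restrictions account for the nonvanishing of all the other coefficients.

Section 5 makes the resulting geometric condition explicit and replaces the unipotent group by a word of polynomial length. Section 6 gives the algorithm, and Section 7 some examples.

## 2. Preliminaries and notation

### 2.1. Kac–Moody groups and flag varieties

We refer to [Ku1, Chapters 6 and 7]. We have $\alpha_j(h_i)=a_{ij}$, fundamental weights $\rho_i$, and $\rho=\sum\rho_i$. We take $G$ minimal and write
$$B=HU,\qquad B^-=HU^-,\qquad x_i(t)=\exp(te_i),\qquad y_i(t)=\exp(tf_i).$$
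The torus $H$ acts on $X$ through its quotient $S=(\mathbb C^*)^r$, whose coordinates are the simple roots.

The variety $X$ is the disjoint union of the cells $X_\sigma=U\sigma B/B$. It is also the disjoint union of the opposite cells $C^\sigma=U^-\sigma B/B$. The closure of $C^u$ is $\bigcup_{\sigma\ge u}C^\sigma$. The cell $\Omega=C^1\simeq U^-$ is open.

Put $N_\sigma=\sigma U^-\sigma^{-1}$, $N_\sigma^+=N_\sigma\cap U$ and $N_\sigma^-=N_\sigma\cap U^-$. These groups act simply transitively on $\sigma\Omega$, $X_\sigma$ and $C^\sigma$ respectively. Multiplication gives isomorphisms of ind-varieties
$$N_\sigma^+\times N_\sigma^-\simeq N_\sigma\simeq N_\sigma^-\times N_\sigma^+. \tag{1}$$

For a dominant weight $\lambda$, let $V_\lambda$ be the maximal integrable module with highest weight vector $v_\lambda$. Let $v_\lambda^*$ be the dual coordinate, and put
$$\Delta_{\sigma,\lambda}(h)=v_\lambda^*(\dot\sigma^{-1}hv_\lambda).$$
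The map $X\to\mathbb P(V_\rho)$ is injective.

### 2.2. Bott–Samelson varieties

Fix a reduced word $\mathbf i=(i_1,\dots,i_N)$ for $w$, and let $g:\Gamma\to\overline X_w$ be the Bott–Samelson resolution. For $\epsilon\in\{0,1\}^N$, let $\overline\Gamma_\epsilon\subset\Gamma$ be the Bott–Samelson variety of the corresponding subword. Its image is $\overline X_{\underline v(\epsilon)}$. Here $\underline v(\epsilon)$ is the product of the subword in the monoid where $\underline s_i^2=\underline s_i$.

Let $*$ denote duality and let $\psi^u(\sigma)$ be the restriction of $\hat\psi^u$ to the fixed point $\sigma$. It vanishes unless $u\le\sigma$. We use two results of [W, §§6–7]. First, $\xi^u=g^*(*\hat\psi^u)$ is the unique class in $K_T(\Gamma)$ such that
$$\chi(\overline\Gamma_\epsilon,\xi^u)=\delta_{u,\underline v(\epsilon)}\quad\text{for all }\epsilon. \tag{2}$$
In particular, $*q_{u,v}^w=\chi(\Gamma,\xi^u\xi^v)$. Second, with $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$,
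$$\psi^u(w)=\sum_{\underline v(\epsilon)=u}\ \prod_{\epsilon_k=1}(1-e^{\beta_k})\prod_{\epsilon_k=0}e^{\beta_k}. \tag{3}$$

### 2.3. The highest monomial

**Proposition 2.1.** *The constant $q_{u,v}^w$ is zero unless $u,v\le w$. If $u,v\le w$, it is a polynomial of degree at most $M_i(w)$ in each $\theta_i$, and*
$$q_{u,v}^w(\mathbf M(w))=(-1)^{l(u)+l(v)+l(w)}.$$

*Proof.* Induction on $N$ and the lifting property of the Bruhat order give
$$\prod_k(1-\underline s_{i_k})=\sum_{u\le w}(-1)^{l(u)}\underline u$$
in the monoid algebra. Also $\sum\beta_k=\rho-w\rho$. By (3), for $u\le w$, the restriction $\psi^u(w)$ is therefore a polynomial in the $e^{\alpha_i}$ of multidegree at most $\mathbf M(w)$. The coefficient of $e^{\rho-w\rho}$ in it is $(-1)^{l(u)}$.

Now use induction on $w$ in the relation
$$q_{u,v}^w\prod_k(1-e^{\beta_k})=\psi^u(w)\psi^v(w)-\sum_{\sigma<w}q_{u,v}^\sigma\,\psi^\sigma(w).$$
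The first assertion follows at once. The right side is a polynomial and the product on the left has constant term $1$, so the Laurent polynomial $q_{u,v}^w$ is a polynomial.

For $\sigma<w$ we have $\mathbf M(\sigma)\le\mathbf M(w)$ and $\mathbf M(\sigma)\neq\mathbf M(w)$. Thus the right side has multidegree at most $2\mathbf M(w)$, and only its first term contributes to $e^{2(\rho-w\rho)}$. ∎

From now on we assume $u,v\le w$. We put $\mathbf M=\mathbf M(w)$ and $L=l(u)+l(v)$.

## 3. Opposite cells in Bott–Samelson varieties

### 3.1. Transversality

Using (1), define $p_\sigma:\sigma\Omega\to X_\sigma$ by $p_\sigma(n^-n^+\sigma B)=n^+\sigma B$. Then
$$C^u\cap\sigma\Omega=p_\sigma^{-1}(C^u\cap X_\sigma),\qquad C^\sigma=p_\sigma^{-1}(\sigma B).$$

**Lemma 3.1.** *Let $Z$ be a smooth $B$-variety and $f:Z\to X$ an equivariant morphism. Then $p_\sigma\circ f$ is smooth along $f^{-1}(C^\sigma)$. Its differential is already surjective on the tangent spaces to the $U$-orbits.*

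*Proof.* Identify $p_\sigma$ with the quotient $N_\sigma\to N_\sigma^-\backslash N_\sigma$. Let $x=n^-\sigma B\in C^\sigma$. The map $n\mapsto p_\sigma(nx)$ on $N_\sigma^+$ is the isomorphism $N_\sigma^+\to N_\sigma^-\backslash N_\sigma$, followed by right translation by $n^-$. Hence it is an isomorphism. ∎

Thus $\Gamma^u=g^{-1}(C^u)$ is smooth of pure codimension $l(u)$. Let $\widetilde\Gamma^u$ be the functorial log resolution of its closure, and let $E^u=\widetilde\Gamma^u\setminus\Gamma^u$ be the boundary, a simple normal crossing divisor.

This resolution commutes with smooth morphisms [Ko, Theorems 3.35 and 3.36]. It is therefore $S$-equivariant, and it has the following property.

> **(P)** Over a neighbourhood of any point of $\Gamma^\sigma$, the pair $(\widetilde\Gamma^u,E^u)$ is the pullback, under the smooth map $p_\sigma\circ g$, of a log resolution of the closure of $C^u\cap X_\sigma$ in $X_\sigma$.

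### 3.2. A geometric description of the basis

The class below is the degree zero part of the motivic Chern class [BSY] of $\Gamma^u$.

**Proposition 3.2.** *The class $\xi^u$ is the direct image of $[\mathcal O_{\widetilde\Gamma^u}(-E^u)]$. Moreover, $R_u=C^u\cap X_w$ is smooth and irreducible of dimension $N-l(u)$.*

*Proof.* Apply (P) and Lemma 3.1 to $\overline\Gamma_\epsilon$. The inverse image $Z$ of $\overline\Gamma_\epsilon$ in $\widetilde\Gamma^u$ is smooth of the expected dimension. It is a normal crossing compactification of $\Gamma^u\cap\overline\Gamma_\epsilon$. The pairing of our direct image with $\overline\Gamma_\epsilon$ is thus $\chi(Z,\mathcal O(-E^u))$.

By Hodge theory,
$$H^k(Z,\mathcal O(-E^u))=\mathrm{Gr}_F^0H^k_c(\Gamma^u\cap\overline\Gamma_\epsilon).$$
The connected group $S$ acts trivially on these spaces. The alternating sum of their dimensions is additive over locally closed decompositions. Its value is $1$ on a point and $0$ on an affine space of positive dimension.

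Choose a cocharacter of $S$ which is negative on all simple roots. The $C^\sigma$ are its attracting sets and the $X_\sigma$ its repelling sets. Hence $\Gamma^u\cap\overline\Gamma_\epsilon$ is the union of the Białynicki-Birula cells of $\overline\Gamma_\epsilon$ whose fixed points lie over $u$. Exactly one cell of $\overline\Gamma_\epsilon$ is a point, namely the fixed point whose repelling set is open. It lies over $\underline v(\epsilon)$. This proves (2) for our class, and so the first assertion.

For a fixed point $\epsilon$ of $\Gamma$, put $v_k=s_{i_1}^{\epsilon_1}\cdots s_{i_k}^{\epsilon_k}$. The tangent weights are the $-v_k\alpha_{i_k}$, so the cell of $\epsilon$ has codimension
$$\#\{k: v_ks_{i_k}<v_k\}.$$
If $v_N=u$, this number equals $l(u)$ only when $v_{k-1}=\min(v_k,v_ks_{i_k})$ for every $k$. This condition determines $\epsilon$, as in [D]. So $\Gamma^u$ is irreducible. It meets the boundary of $\Gamma$ properly by Lemma 3.1, and hence contains $R_u$ as a dense open subset. ∎

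## 4. Structure constants and logarithmic forms

### 4.1. Mixing spaces

For $\mathbf m\in\mathbb N^r$, let $\mathbb P=\prod_i\mathbb P^{m_i}$, with coordinates $z_i=(z_{i,0},\dots,z_{i,m_i})$. Let $F$ be the sum of the divisors $z_{i,0}=0$. We identify its complement with $\mathbb A^{\mathbf m}$ by setting $z_{i,0}=1$.

For an $S$-variety $Z$, let $Z_{\mathbb P}$ be the quotient of $\prod_i(\mathbb C^{m_i+1}\setminus0)\times Z$ by the action
$$s\cdot(z,x)=\big((\alpha_i(s)z_i)_i,\ sx\big).$$
The associated homomorphism in $K$-theory sends $e^{\alpha_i}$ to $\mathcal O_i(1)$.

The image $\overline U$ of $U$ in $\mathrm{Aut}(\Gamma)$ is a unipotent algebraic group. It is generated by the $x_i(t)$, because the $e_i$ generate its Lie algebra. The $S$-equivariant morphisms $\prod_i\mathbb C^{m_i+1}\to\overline U$ form a finite-dimensional unipotent group acting on $\Gamma_{\mathbb P}$. Let $\mathcal U_{\mathbf m}$ be its subgroup generated by the groups
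$$\mathcal U^{(i)}=\{z\mapsto x_i(\ell(z_i)) : \ell\text{ a linear form}\}.$$
Evaluation at a point with all $z_i\ne0$ maps $\mathcal U_{\mathbf m}$ onto $\overline U$. On $\mathbb A^{\mathbf m}$, every constant element of $\overline U$ comes from $\mathcal U_{\mathbf m}$.

Put $d(\mathbf m)=|\mathbf m|+N-L$ and
$$\mathcal I_{\mathbf m}=\{(\gamma,z,x)\in\mathcal U_{\mathbf m}\times\mathbb A^{\mathbf m}\times R_u:\ \gamma(z)x\in R_v\}.$$
The map $(\gamma,z,x)\mapsto(z,x,\gamma(z)x)$ from $\mathcal I_{\mathbf m}$ to $\mathbb A^{\mathbf m}\times R_u\times R_v$ is smooth and surjective. Its fibres are cosets of unipotent groups. Hence $\mathcal I_{\mathbf m}$ is irreducible of dimension $\dim\mathcal U_{\mathbf m}+d(\mathbf m)$.

### 4.2. The geometric criterion

**Theorem 4.1.** *Let $\mathbf m\le\mathbf M$. Then $q_{u,v}^w(\mathbf m)\neq0$ if and only if the projection $\mathcal I_{\mathbf m}\to\mathcal U_{\mathbf m}$ is dominant.*

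*Proof.* We work on the mixing space for $\mathbf M$, so $\mathbb P=\prod\mathbb P^{M_i}$.

*Step 1: a compactification.* Let $\mathcal Y$ be the variety of triples
$$(\gamma,\tilde x,\tilde x')\in\mathcal U_{\mathbf M}\times\widetilde\Gamma^u_{\mathbb P}\times\widetilde\Gamma^v_{\mathbb P}$$
whose images $x,x'\in\Gamma_{\mathbb P}$ satisfy $\gamma x=x'$. Let $D$ be the sum of the pullbacks of $E^u$, $E^v$ and $F$.

In a local trivialization over $\mathbb P$, consider the map
$$(\gamma,z,x)\mapsto\big(z,\ p_\sigma g(x),\ p_{\sigma'}g(\gamma(z)x)\big).$$
By Lemma 3.1 it is smooth wherever $g(x)\in C^\sigma$ and $g(\gamma(z)x)\in C^{\sigma'}$. Indeed, varying $\gamma$ alone gives all directions in the last factor. By (P), $\mathcal Y$ is therefore smooth of the expected dimension, and $D$ has simple normal crossings.

The same argument applies to every $\overline\Gamma_\epsilon$. So $\mathcal I_{\mathbf M}$ is dense in $\mathcal Y$, and $\mathcal Y$ is irreducible.

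Let $Y$ be the fibre of $\mathcal Y$ over a general $\gamma$. Let $Y_{\mathbf m}\subset Y$ be the inverse image of a general product of linear subspaces $\prod\mathbb P^{m_i}\subset\mathbb P$. By generic smoothness and Bertini's theorem, $Y_{\mathbf m}$ is empty or smooth and projective of pure dimension $d(\mathbf m)$. The divisor $D$ has simple normal crossings on it, and $Y_{\mathbf m}\cap\mathcal I_{\mathbf M}$ is dense in it.

*Step 2: the Euler characteristic.* Put $\eta_i=1-[\mathcal O_i(-1)]$. The image of $*q_{u,v}^w$ in $K(\mathbb P)$ is $\sum_{\mathbf k}q_{u,v}^w(\mathbf k)(-\eta)^{\mathbf k}$. Also
$$\chi\big(\mathbb P,\ \eta^{\mathbf k}\eta^{\mathbf M-\mathbf m}\,\mathcal O(-F)\big)=\delta_{\mathbf k,\mathbf m}.$$
The connected unipotent group $\mathcal U_{\mathbf M}$ acts trivially on $K(\Gamma_{\mathbb P})$. Proposition 3.2 and the transversality in Step 1 therefore give
$$(-1)^{|\mathbf m|}q_{u,v}^w(\mathbf m)=\chi(Y_{\mathbf m},\mathcal O(-D)). \tag{4}$$

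*Step 3: vanishing.* On the closure of $C^u$ in $\mathbb P(V_\rho)$, the only nonzero coordinates are those of weights $\mu\le u\rho$. The coordinate of weight $u\rho$ vanishes exactly on the boundary. It defines an effective divisor $\Theta_u$ on $\widetilde\Gamma^u_{\mathbb P}$ with support $E^u_{\mathbb P}$.

A coordinate of weight $\mu$, multiplied by a polynomial in $z$ of multidegree $u\rho-\mu$, is a section of $\mathcal O(\Theta_u)$. Thus $|\Theta_u|$ has no base point, and it separates the points of $R_u$ in each fibre over $\mathbb P$.

It follows that $\Theta=\Theta_u+\Theta_v+F$ is nef and big on every component of $Y_{\mathbf m}$. Its support is $D$, so $\lceil\varepsilon\Theta\rceil=D$ for small rational $\varepsilon>0$. The Kawamata–Viehweg theorem gives $H^k(Y_{\mathbf m},K_{Y_{\mathbf m}}+D)=0$ for $k>0$. By Serre duality and (4),
$$(-1)^{N-L}q_{u,v}^w(\mathbf m)=\dim H^0(Y_{\mathbf m},K_{Y_{\mathbf m}}+D). \tag{5}$$

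*Step 4: descent from the highest monomial.* By Proposition 2.1, $H^0(Y,K_Y+D)$ has dimension one. Let $s$ be a generator.

We claim that $Y$ is irreducible. Over a dense open subset of $\mathcal U_{\mathbf M}$ the family $\mathcal Y$ is smooth. Its Stein factorization there is an étale covering, which is connected because $\mathcal Y$ is irreducible. So $\chi(\mathcal O(-D))$ takes the same value on all components of $Y$. These values add up to $\pm1$, and there is only one component.

The zero locus of $s$ is thus a proper closed subset of $Y$. Since the linear subspaces are general, it contains no component of $Y_{\mathbf m}$. By adjunction,
$$\mathcal O(K_{Y_{\mathbf m}}+D)=\big(\mathcal O(K_Y+D)\otimes\mathcal O(\mathbf M-\mathbf m)\big)\big|_{Y_{\mathbf m}}.$$
The product $s\prod_i z_{i,0}^{M_i-m_i}$ is a nonzero section of this bundle whenever $Y_{\mathbf m}$ is nonempty. By (5), $q_{u,v}^w(\mathbf m)\ne0$ if and only if $Y_{\mathbf m}\neq\emptyset$.

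Finally, $Y_{\mathbf m}\neq\emptyset$ means that the general fibre of $\mathcal I_{\mathbf M}$ has a point over a general product of affine subspaces of dimensions $m_i$. Affine changes of the coordinates $z_i$ preserve $\mathcal U_{\mathbf M}$, so we may take these to be coordinate subspaces. The restriction $\mathcal U_{\mathbf M}\to\mathcal U_{\mathbf m}$ is surjective, and the theorem follows. ∎

## 5. An explicit criterion

### 5.1. Definitions

For $a=(a_1,\dots,a_N)$, put $y_{\mathbf i}(a)=y_{i_1}(a_1)\cdots y_{i_N}(a_N)$. The map $a\mapsto y_{\mathbf i}(a)B$ is birational onto $\overline X_w$. For an index $j$ and a parameter $t$, put
$$f_k=1+t\sum_{l\le k,\ i_l=j}a_l\qquad(0\le k\le N).$$
Define $e_j^t(a)=a'$ by
$$a'_k=\begin{cases}a_k/(f_{k-1}f_k)&\text{if } i_k=j,\\ a_k\,f_k^{-a_{j,i_k}}&\text{if } i_k\ne j.\end{cases}$$

The elements $x_j(t)$ and $y_i(c)$ commute for $i\neq j$. With $f=1+tc$, we have $x_j(t)y_j(c)=y_j(c/f)f^{h_j}x_j(t/f)$. Induction on $N$ gives
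$$x_j(t)\,y_{\mathbf i}(a)=y_{\mathbf i}(e_j^t(a))\,f_N^{h_j}\,x_j(t/f_N). \tag{6}$$
These formulas are standard in total positivity and the theory of geometric crystals [BZ], [BKa].

**Definition 5.1.** Choose a reduced expression $u=s_{k_p}\cdots s_{k_1}$ and an indeterminate $\tau$. Start from the *reversed* word $(i_N,\dots,i_1)$ and the coordinates $(a_N,\dots,a_1)$. Apply $e_{k_1}^\tau,\dots,e_{k_p}^\tau$ in this order. Let $\phi_b(a)$ be the leading coefficient at $\tau=\infty$ of the quantity $f_N$ at step $b$. We put
$$\Phi_u=(\phi_1,\dots,\phi_p),$$
and define $\Phi_v$ in the same way.

Given $\mathbf m$, put $m'_j=\min(m_j,L)$ and $n=N+|\mathbf m'|$. Let $(j_1,j_2,\dots)$ be the word $(1,\dots,r)$ repeated $n+n^2$ times. With independent variables $c_{k,b}$ and $z_{j,b}$, put
$$t_k=c_{k,0}+\sum_{b=1}^{m'_{j_k}}c_{k,b}\,z_{j_k,b},\qquad e=e_{j_1}^{t_1}\circ e_{j_2}^{t_2}\circ\cdots.$$
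We define the $L\times n$ matrix
$$J=\frac{\partial\big(\Phi_u(a),\ \Phi_v(e(a))\big)}{\partial(a,z)},$$
with entries in $\mathbb Q(a,z,c)$.

### 5.2. The link with opposite cells

By (1), the quotient $U^-/(U^-\cap u^{-1}U^-u)$ is an affine space of dimension $l(u)$. Let $\pi_u:\Omega\to\mathbb A^{l(u)}$ be the quotient map. For $y\in U^-$, its fibre through $yB$ is $y\dot u^{-1}C^u$.

**Lemma 5.2.**

1. *The fibre of $\pi_u$ through a general point of $X_w$ has the form $n_1C^u$ with $n_1\in U$.*
2. *The map $\Phi_u$ is the composite of $a\mapsto\pi_u(y_{\mathbf i}(a)B)$ with a dominant rational self-map of $\mathbb A^{l(u)}$.*

*Proof.* (1) Let $y=y_{\mathbf i}(a)$ with $a$ general. Then $y^{-1}B$ is general in $\overline X_{w^{-1}}$. Since $u^{-1}\le w^{-1}$, it lies in the open set $u^{-1}\Omega$. Hence $y\dot u^{-1}\in UB^-$, which proves the assertion.

(2) Put $u_b=s_{k_1}\cdots s_{k_b}$ and $\Delta_b=\Delta_{u_b,\rho_{k_b}}$. Since $u_b$ is a prefix of $u^{-1}$, we have $U^-\cap u^{-1}U^-u\subset u_bU^-u_b^{-1}$. So the functions $y\mapsto\Delta_b(y^{-1})$ factor through $\pi_u$.

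These functions are algebraically independent. To see this, evaluate $\Delta_b$ at $y_{k_1}(c_1)\cdots y_{k_p}(c_p)$. Taking the highest coefficient in $c_1$ replaces the extremal coordinate of weight $u_b\rho_{k_b}$ by its reflection under $s_{k_1}$, and similarly at the following steps. After $b$ steps we reach the highest weight coordinate, which is $U^-$-invariant. The lexicographically leading monomial thus has the form $c_1^{d_1}\cdots c_{b-1}^{d_{b-1}}c_b$. These exponent vectors are linearly independent.

Now consider the linear form $v_{\rho_{k_b}}^*\circ x_{k_b}(\tau)\cdots x_{k_1}(\tau)$. Its component on the weight $\mu$ is a multiple of $\tau^{\mathrm{ht}(\rho_{k_b}-\mu)}$. For $\tau\neq0$, the product of the $x$'s lies in $B^-u_b^{-1}B^-$. So only weights $\mu\ge u_b\rho_{k_b}$ occur, and the weight $u_b\rho_{k_b}$ does occur.

Apply this form to $\bar y\,v_{\rho_{k_b}}$, where $\bar y=y_{i_N}(a_N)\cdots y_{i_1}(a_1)$. By (6), the result is the product of the $f_N$ at the steps $b'\le b$ with $k_{b'}=k_b$. Since $u_b\le w^{-1}$, the function $\Delta_b(\bar y)$ is not identically zero. Comparing leading coefficients in $\tau$ gives
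$$\prod_{b'\le b,\ k_{b'}=k_b}\phi_{b'}(a)=\kappa_b\,\Delta_b(\bar y)=\pm\kappa_b\,\Delta_b(y_{\mathbf i}(a)^{-1}),$$
with constants $\kappa_b\neq0$. The second equality holds by homogeneity in $a$. These relations are triangular in the $\phi_b$, which proves (2). ∎

**Proposition 5.3.** *The projection $\mathcal I_{\mathbf m}\to\mathcal U_{\mathbf m}$ is dominant if and only if, for some $\gamma\in\mathcal U_{\mathbf m}$, the rational map*
$$F_\gamma:\mathbb A^{\mathbf m}\times X_w\dashrightarrow\mathbb A^L,\qquad(z,x)\mapsto\big(\pi_u(x),\ \pi_v(\gamma(z)x)\big)$$
*is dominant.*

*Proof.* For both maps, the source and target are irreducible and their dimensions differ by $d(\mathbf m)$. Such a map is dominant if some fibre has a component of dimension $d(\mathbf m)$. Conversely, if it is dominant, the fibre through a general point has this dimension.

Suppose that $n_1C^u$ and $n_2C^v$ are fibres of $\pi_u$ and $\pi_v$, with $n_1,n_2\in U$. The corresponding fibre of $F_\gamma$ is the translate by $n_1$ of the fibre of $\mathcal I_{\mathbf m}$ over $n_2^{-1}\gamma n_1$.

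By Lemma 5.2(1), such $n_1,n_2$ exist. So every fibre of $\mathcal I_{\mathbf m}$ is isomorphic to a fibre of some $F_\gamma$. By the same lemma, the fibre of any $F_\gamma$ through a general point has this form. This proves both implications. ∎

### 5.3. Reduction to a short word

**Theorem 5.4.** *Let $u,v\le w$ and $\mathbf m\le\mathbf M(w)$. Then $q_{u,v}^w(\mathbf m)\ne0$ if and only if $J$ has rank $L$.*

*Proof.* By Theorem 4.1 and Proposition 5.3, nonvanishing is equivalent to the dominance of some $F_\gamma$.

This condition is the same for $\mathbf m$ and for $\mathbf m'$. Indeed, a nonzero maximal minor of $dF_\gamma$ uses at most $L$ of the variables $z_{j,b}$, and we can specialize the others to general constants. Conversely, we can add unused variables. So we assume $\mathbf m=\mathbf m'$.

Put $\mathcal C=\mathcal U^{(1)}\cdots\mathcal U^{(r)}$. By (6) and Lemma 5.2(2), $J$ has rank $L$ exactly when $F_\gamma$ is dominant for some $\gamma\in\mathcal C^{\,n+n^2}$. It remains to show that these elements suffice.

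Suppose that some $F_\gamma$ is submersive at a point $p$. The group $\mathcal U_{\mathbf m}$ acts on the Grassmann bundle $\mathcal G$ of tangent subspaces of codimension $l(u)$ in $\mathbb A^{\mathbf m}\times X_w$. We have $\dim\mathcal G\le n+n^2$.

Let $\zeta=(p,\ker d_p\pi_u)\in\mathcal G$. Let $\mathcal V\subset\mathcal G$ be the open set of subspaces, based over $\Omega$, on which $d\pi_v$ is surjective. Then $\gamma\zeta\in\mathcal V$.

The closures $O_k=\overline{\mathcal C^k\zeta}$ form an increasing sequence of irreducible subvarieties. So $O_k=O_{k+1}$ for some $k\le n+n^2$. This $O_k$ is stable under every $\mathcal U^{(i)}$, and hence contains $\gamma\zeta$. The open set $\mathcal V$ therefore meets $\mathcal C^k\zeta$.

We obtain $\gamma'\in\mathcal C^k\subset\mathcal C^{\,n+n^2}$ such that $F_{\gamma'}$ is submersive at $p$. ∎

**Corollary 5.5.** *If $u,v\le w$, every monomial $\theta^{\mathbf m}$ with $\min(L,M_i)\le m_i\le M_i$ for all $i$ occurs in $q_{u,v}^w$.*

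*Proof.* The matrix $J$ is the same for $\mathbf m$ and $\mathbf M$. Apply Proposition 2.1. ∎

## 6. The algorithm

**Theorem 6.1.** *There is a randomized polynomial time algorithm with the following behaviour. Its input consists of $A$ and $\mathbf m$ in binary, and reduced words for $u,v,w$. It always rejects if $q_{u,v}^w(\mathbf m)=0$, and otherwise accepts with probability at least $1/2$.*

*Proof.* A word in the simple reflections acts on the root lattice by a matrix whose entries have polynomially many bits. We can therefore compute descents and $\mathbf M(w)$ in polynomial time. To test $u\le w$, read $\mathbf i$ from right to left and replace $u$ by $\min(u,us_{i_k})$ at each step. We have $u\le w$ exactly when the result is $1$. By Proposition 2.1, we reject unless $u,v\le w$ and $\mathbf m\le\mathbf M(w)$.

Each $e_j^t$ has a subtraction-free arithmetic circuit of polynomial size, the powers being computed by repeated squaring. Since $n\le N+rL$, the same holds for $e$ and for the quantities $f_N$ of Definition 5.1.

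To obtain a circuit for $\Phi_u$, record at each gate its degree in $\tau$ and its leading coefficient. Products and quotients are immediate. At a sum, keep the term of larger degree, or add the two leading coefficients if the degrees agree. No cancellation occurs, because all these coefficients are positive for positive $a$. The degrees have polynomially many bits. The same construction applies to $\Phi_v$.

Differentiating gate by gate gives a circuit for $J$. Let $Q$ be an $n\times L$ matrix of new variables. Then $J$ has rank $L$ if and only if $\det(JQ)\ne0$. Use a division-free circuit for the determinant, and carry numerators and denominators separately. This produces a division-free integer circuit of polynomial size which is nonzero exactly when $J$ has rank $L$.

Deciding whether such a circuit is nonzero is in RP, with no restriction on its degree [IM]. We conclude by Theorem 5.4. ∎

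Taking $\mathbf m=0$ gives the result for ordinary $K$-theory. Taking $|\mathbf m|=L-N$ gives it for ordinary and equivariant cohomology.

## 7. Examples

### 7.1. Coxeter elements

Let $A$ be arbitrary, $w=s_1\cdots s_r$ and $u=v=s_k$. Then $\Phi_u=\Phi_v=a_k$.

If $a_{jk}\ne0$ for some $j<k$, then $e_j^t$ multiplies $a_k$ by $(1+ta_j)^{-a_{jk}}$. The two functions are independent, and every $\theta^{\mathbf m}$ with $\mathbf m\le\mathbf M$ occurs.

Otherwise $e$ adds $\sum_{j_l=k}t_l$ to $1/a_k$. The monomials that occur are then those with $\mathbf m\le\mathbf M$ and $m_k\ge1$.

### 7.2. The case $SL(3,\mathbb C)$

The two cases above agree with the values computed in [W, §8]:
$$q_{s_1,s_1}^{s_2s_1}=(1+\theta_2)(1+2\theta_1+\theta_2+\theta_1\theta_2),\qquad q_{s_1,s_1}^{s_1s_2}=\theta_1(1+\theta_1)(1+\theta_2).$$

For $u=v=w=s_1s_2$ we have $\mathbf M=(2,1)$ and $\Phi_u=(a_2,a_1a_2)$. The criterion asks that the variables $z$ move both coordinates independently. This gives $m_1\ge1$ and $m_1+m_2\ge2$, in agreement with
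$$q_{w,w}^w=\theta_1(\theta_1+\theta_2+\theta_1\theta_2).$$
The monomial $\theta_1^2$ is detected by $x_1(z_{1,2})\,x_2(1)\,x_1(z_{1,1})$. No word with distinct letters detects it.

### 7.3. A hyperbolic case

Let $r=2$ and $a_{12}=a_{21}=-3$. The entries of $\mathbf M(w)$ grow like $((3+\sqrt5)/2)^{l(w)}$. By Corollary 5.5, the number of monomials $\theta^{\mathbf m}$ in any nonzero $q_{u,v}^w$ is exponential in $l(w)$. Theorem 6.1 tests any given one in polynomial time.
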